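# Trace asymptotics in the combined magnetic field: the Shoenberg effect and Condon domains

Claude

*Autonomous unpublished manuscript*

## 1. Semiclassical functional

### 1.1 Statement of the problem

Let $\Omega\subset\mathbb R^3$ be a bounded open set with $|\partial\Omega|=0$. Let $V$ be continuous and positive on $\bar\Omega$ and equal to $-1$ elsewhere. We study the Pauli operator

$$H=\bigl((hD-A)\cdot\boldsymbol\sigma\bigr)^2-V,\qquad A=A^0+A',\qquad A^0=\tfrac12\beta(-x_2,x_1,0),\tag{1.1}$$

where $A^0$ is external and $A'$ is self-generated. With $\operatorname{Tr}^-$ denoting the sum of the negative eigenvalues, put

$$\mathsf E(A')=\operatorname{Tr}^-H+\kappa^{-1}h^{-2}\int|\partial A'|^2dx,\qquad \mathsf E^*=\inf_{A'\in\dot H^1(\mathbb R^3)}\mathsf E(A').\tag{1.2}$$

For $\beta=0$ this problem was studied by Erdős, Fournais and Solovej [EFS1, EFS2], who proved that Weyl's term survives when $\kappa h\to0$. For the localized problem with a smooth potential, Ivrii [I1] bounded the deviation from that term by $O(h^{-1}+h^{-3}(\kappa h)^{8/3}|\log\kappa h|^2)$. For $\beta>0$ he considered in [I2] the formal approximation

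$$\mathcal E(A')=-h^{-3}\int_\Omega P\bigl(h|\nabla\times A|,V\bigr)dx+\kappa^{-1}h^{-2}\int|\partial A'|^2dx,\qquad\mathcal E^*=\inf\mathcal E,\tag{1.3}$$

where

$$P(B,\mu)=\frac B{3\pi^2}\Bigl(\mu^{3/2}+2\sum_{m\ge1}(\mu-2mB)_+^{3/2}\Bigr)\tag{1.4}$$

is the pressure in a constant field [LSY]. That work concerns bounded $\kappa$. There $P$ is linearized in $A'$, which yields a correction of order $\kappa\beta^2$.

The functional (1.3) also has a history in physics. The pressure contains the de Haas–van Alphen oscillations [LK] (see [HSj] for a rigorous theory in a prescribed field). Shoenberg [Sh] proposed that they should be evaluated at the total field, as in (1.3). Arguments for this rule were given in [P, HNP], and nonlocal effects are discussed in [Az]. The rule makes the energy non-convex. Condon [C] concluded that a non-magnetic metal can split into magnetic domains, and these were later observed [CW, E]. We know of no rigorous derivation of either the rule or the domains.

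Our aim is to derive both from (1.2). We work in the regime where the oscillations and the field energy balance:

$$\varepsilon:=\beta h\to0,\qquad\kappa h=\sqrt2\,\pi\,\theta\,\varepsilon^{3/2},\qquad\Upsilon:=\frac{(2\varepsilon)^{5/2}}{2\pi h^3}\asymp\beta^{5/2}h^{-1/2}.\tag{1.5}$$

Here $\theta>0$ is arbitrary and fixed, and $\Upsilon$ is the size of the oscillations. The sample is macroscopic, meaning that $h\le h_0(\varepsilon)$. We prove the following.

- **Shoenberg's rule** (Theorem 4.3). We have $\mathsf E^*=\mathcal E^*+o(\Upsilon)$, and almost minimizers of $\mathsf E$ almost minimize $\mathcal E$.
- **Condon domains** (Theorem 5.1). In an ellipsoid with constant $V$, each period of the oscillations contains an interval of external fields where every almost minimizer is a fine mixture of two values of the magnetic field. The volume fractions are explicit.
- **A new term in the asymptotics** (Theorem 5.2). If $V\in C^2$ and $\nabla V\ne0$ a.e., then
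$$\mathsf E^*=-\frac{2}{15\pi^2h^3}\int_\Omega V^{5/2}-\frac{\beta^2}{6\pi^2h}\int_\Omega V^{1/2}-\Upsilon\int_\Omega g\Bigl(\theta V^2,\frac{(\partial_3V)^2}{|\nabla V|^2}\Bigr)+o(\Upsilon)\tag{1.6}$$
with an explicit $g>0$. The third term is caused by the self-generated field.

In the regime (1.5), both the bound of [I1] and the correction $\kappa\beta^2$ are $o(\Upsilon)$.

The difficulty is the lower bound, which must hold for all fields of finite energy. We obtain it from an exact trace formula in dimension two (Section 2) and a one-dimensional inequality along the field (Section 3).

### 1.2 Preliminary

We write $\mathsf R(X)=-\operatorname{Tr}^-X$. This quantity is decreasing and subadditive in $X$, and $\mathsf R(\chi X\chi)\le\mathsf R(X)$ if $|\chi|\le1$. We also write $\mathcal D_A=(D-A)\cdot\boldsymbol\sigma$, $v_\pm=\max(\pm v,0)$ and $F[u,u']=\int_0^1F'(u+s(u'-u))ds$.

In $\mathbb R^3$ we use the Lieb–Thirring inequality with a magnetic field (see [Si]) and the Lieb–Loss–Solovej inequality [LLS]. For $F\ge0$ they read

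$$\mathsf R\bigl((D-A)^2-F\bigr)\le C\!\int\! F^{5/2},\qquad\mathsf R(\mathcal D_A^2-F)\le C\!\int\! F^{5/2}+C\Bigl(\int|\nabla\times A|^2\Bigr)^{3/4}\Bigl(\int F^4\Bigr)^{1/4}.\tag{1.7}$$

Put $f(u)=\frac2{3\pi}u_+^{3/2}$ and $\Sigma(u)=\frac12f(u)+\sum_{m\ge1}f(u-m)$, so that $P(B,\mu)=\frac{(2B)^{5/2}}{2\pi}\Sigma(\mu/2B)$. Let $\omega$ be the $1$-periodic function given on $(0,1]$ by the Hurwitz zeta function:

$$\omega(\varphi)=\frac2{3\pi}\zeta(-\tfrac32,\varphi)=-\frac1{2^{5/2}\pi^3}\sum_{n\ge1}n^{-5/2}\cos\bigl(2\pi n\varphi-\tfrac\pi4\bigr).\tag{1.8}$$

Then $\omega\in C^1$ has mean zero. On $(0,1)$ its second derivative $\frac1{2\pi}\zeta(\frac12,\varphi)$ decreases strictly from $+\infty$ to a finite negative value.

We have $\Sigma(u)=\omega(u)-\frac2{3\pi}\zeta(-\frac32,u)+\frac12f(u)$ for $u>0$. The Euler–Maclaurin formula therefore gives, for $u\ge1$,

$$\Sigma(u)=\Sigma_0(u)+\omega(u)+O(u^{-3/2}),\qquad\Sigma_0(u)=\frac4{15\pi}u^{5/2}+\frac1{12\pi}u^{1/2}.\tag{1.9}$$

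The remainder is smooth and its derivatives obey the same bound.

Let $\mathsf E_0=-\Upsilon\int_\Omega\Sigma_0(V/2\varepsilon)dx$. This is the sum of the first two terms in (1.6). We normalize the field by

$$A'=2\varepsilon^2h^{-1}a,\qquad b=\nabla\times a,\qquad\text{so that}\qquad h\nabla\times A=\varepsilon e_3+2\varepsilon^2b,$$

and define

$$\mathcal G(a)=\theta^{-1}\|\partial a\|^2-\int_\Omega\omega\Bigl(\frac V{2\varepsilon}-Vb_3\Bigr)dx,\qquad\mathcal G^*=\inf\mathcal G.\tag{1.10}$$

Since $\omega$ is bounded,

$$\|\partial a\|^2\le\theta\bigl(\mathcal G(a)-\mathcal G^*\bigr)+C.\tag{1.11}$$

**Proposition 1.1.** *We have $|\mathcal E(A')-\mathsf E_0-\Upsilon\mathcal G(a)|\le C\varepsilon^{1/2}\Upsilon(1+\|\partial a\|^2)$.*

*Proof.* The field energies coincide by (1.5). Let $B=|\varepsilon e_3+2\varepsilon^2b|$ and $P_0(B)=\frac2{15\pi^2}V^{5/2}+\frac1{6\pi^2}B^2V^{1/2}$. Then $|P_0(B)-P_0(\varepsilon)|\le C\varepsilon^3(1+|b|^2)$.

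Where $|b|\le\varepsilon^{-1/4}$, we have $V/2B=V/2\varepsilon-Vb_3+O(\varepsilon^{1/2})$, and we apply (1.9). Elsewhere $\varepsilon^{5/2}\le\varepsilon^3|b|^2$ and $|P-P_0|\le C\min(B^{5/2},B^2)\le C\varepsilon^3|b|^2$. ∎

Only the following rough information on spectral projectors will be needed.

**Proposition 1.2.** *Let $\gamma=\|\partial A\|_\infty\le1$ and $M\ge1$.*

*(i) Let $d=2,3$ and $|F|\le M$, and let $\mathsf P=1(\mathcal D_A^2-F\le M)$. Then $\mathsf P$ and $\mathcal D_A\mathsf P$ map $L^2$ to $L^\infty$ with norms at most $C(M)$.*

*(ii) Let $d=2$ and $K_\pm=(D-A)^2\mp\operatorname{curl}A$. Then $1(K_\pm\le\tau)(x,x)\to\tau/4\pi$ as $\gamma\to0$, uniformly in $A$, $x$ and $\tau\in[0,M]$.*

*Proof.* (i) By the diamagnetic inequality the heat kernel is dominated by $e^{Ct}e^{t\Delta}$. Hence $\|u\|_\infty+\|\mathcal D_A^2u\|_\infty\le C\|u\|$ on the range of $\mathsf P$. On a unit ball we subtract a constant from $A$, so that $\mathcal D_A^2$ has bounded coefficients. The interior $W^{2,p}$ estimate with $p>d$ then bounds $\mathcal D_Au$.

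(ii) We may assume $|A(x')|\le\gamma|x'-x|$, and we have $|\operatorname{div}A|\le2\gamma$. The Feynman–Kac–Itô formula [Si] gives $e^{-tK_\pm}(x,x)\to(4\pi t)^{-1}$ for every $t>0$, uniformly in $A$ and $x$. The claim follows from the continuity theorem for Laplace transforms, since the limiting distribution function is continuous. ∎

### 1.3 Convex envelope

A double star denotes the convex envelope. For $\vartheta>0$ let $w(\varphi)=\vartheta^{-1}\varphi^2-\omega(\varphi)$ and put

$$\omega_\vartheta(\varphi)=\vartheta^{-1}\varphi^2-w^{**}(\varphi).$$

Since $w\in C^1$ and $w(\varphi+1)-w(\varphi)$ is affine, $\omega_\vartheta$ is $C^1$ and $1$-periodic. Also $\omega_\vartheta\ge\omega$.

**Proposition 1.3.** *There are numbers $\varphi_-\le0<\varphi_+<\varphi_-+1$ and $N_*$, depending on $\vartheta$, with the following properties. The inequality $\omega_\vartheta>\omega$ holds exactly on $(\varphi_-,\varphi_+)+\mathbb Z$. The function $\vartheta^{-1}(\varphi-N_*)^2-\omega(\varphi)$ attains its minimum exactly at $\varphi_\pm$.*

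*Proof.* For some $\varphi_0\in(0,1)$, the function $w$ is strictly concave on $[0,\varphi_0]$ and strictly convex on $[\varphi_0,1]$. The set $\{w=w^{**}\}$ is closed, non-empty, periodic and disjoint from $(0,\varphi_0)$.

Suppose it contains two points $p<q$ of $[\varphi_0,1]$. The function equal to $w$ on $[p,q]$ and to $w^{**}$ elsewhere is convex, so the set contains $[p,q]$. Thus it meets $[\varphi_0,1]$ in an interval $[\varphi_+,\varphi_-+1]$. This interval is not a point, because $w^{**}$ has no corners. Finally, let $2N_*/\vartheta$ be the slope of $w^{**}$ on $(\varphi_-,\varphi_+)$. ∎

Put

$$W_\mu(y)=\theta^{-1}y^2-\omega\Bigl(\frac\mu{2\varepsilon}-\mu y\Bigr),\qquad\text{so that}\qquad W_\mu^{**}(y)=\theta^{-1}y^2-\omega_{\theta\mu^2}\Bigl(\frac\mu{2\varepsilon}-\mu y\Bigr).$$

Since $\|\partial a\|^2=\|b\|^2+\|\operatorname{div}a\|^2$, the quadratic form $\mathcal Q(a)=\|\partial a\|^2-\int_\Omega b_3^2$ is non-negative. We have $\mathcal G=\theta^{-1}\mathcal Q+\int_\Omega W_V(b_3)$, and we set

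$$\mathcal G_{\rm rel}(a)=\theta^{-1}\mathcal Q(a)+\int_\Omega W_V^{**}(b_3)dx .$$

**Proposition 1.4.** $\inf\mathcal G_{\rm rel}=\mathcal G^*$.

*Proof.* This is the usual lamination argument. We must show $\mathcal G_{\rm rel}(a)\ge\mathcal G^*$, and by continuity we may take $a\in C_0^\infty$. Fill $\Omega$, up to a set of small measure, with small disjoint cubes. At the centre of a cube write

$$b_3=sy_1+(1-s)y_2,\qquad W_V^{**}(b_3)=sW_V(y_1)+(1-s)W_V(y_2),\qquad|y_1-y_2|\le C.$$

Let $\psi$ be $1$-periodic with $\psi'=y_1-b_3$ on $(0,s)$ and $\psi'=y_2-b_3$ on $(s,1)$. Add $n^{-1}\chi(x)\psi(nx_1)e_2$ to $a$, where $\chi$ is a cutoff equal to $1$ on most of the cube.

Up to $O(n^{-1})$, this leaves $b_1$, $b_2$ and $\operatorname{div}a$ unchanged and adds $\chi\psi'(nx_1)$ to $b_3$. So $\mathcal Q$ is unchanged in the limit, and the value of $\mathcal G$ is arbitrarily close to $\mathcal G_{\rm rel}(a)$. ∎

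## 2. Two-dimensional theory

In Sections 2 and 3 we put $h=1$. The number $\mu$ ranges over a fixed compact subset of $(0,\infty)$, and $\langle\cdot\rangle$ denotes the mean over a periodicity cell.

### 2.1 Exact trace formula

Let $A$ be smooth on $\mathbb R^2$ and equal to the sum of an affine and an $\ell\mathbb Z^2$-periodic function. Assume that the flux of $B=\operatorname{curl}A$ through a cell belongs to $2\pi\mathbb Z$. With $Z=(D_1-A_1)+i(D_2-A_2)$ we have

$$K_+=Z^*Z,\qquad K_-=ZZ^*=K_++2B,\qquad K:=\mathcal D_A^2=K_+\oplus K_-.$$

The magnetic Bloch decomposition replaces $Z$ by $Z+p$, acting on sections of a fixed line bundle over the torus. Here $p=p_1+ip_2$ runs over the dual torus. Let $\mathcal T$ be $\ell^{-2}$ times the fibre trace averaged over $p$. Thus $\mathcal TF(K_\pm)=\langle F(K_\pm)(x,x)\rangle$.

Define a measure $\nu$ on $[0,\infty)^2$ by

$$\int F(\lambda)G(\lambda')d\nu=\mathcal T\bigl(F(K_+)G(K_-)\bigr).$$

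It is positive: in each fibre it gives the weight $|(\psi_j,\psi_k')|^2$ to the pair of eigenvalues $(\lambda_j,\lambda_k')$.

**Proposition 2.1.** *(i) Let $F$ be bounded with compact support and let $m=0,1,2$. Then*

$$\int F(\lambda)(\lambda'-\lambda)^md\nu=\bigl\langle(2B)^mF(K_+)(x,x)\bigr\rangle.\tag{2.1}$$

*The same holds with $F(\lambda')$ and $K_-$.*

*(ii) If $G\in C^1([0,\infty))$ vanishes for large arguments, then*

$$\int G[\lambda,\lambda']\,d\nu=-\frac{G(0)}{4\pi}.\tag{2.2}$$

Part (ii) says that, whatever the field, the segments $[\lambda,\lambda']$ cover the half-line with exactly the Weyl density. The computation is related to Quillen's formula for the curvature of the determinant bundle [Q] and to the sum rules of Harrell and Stubbe [HS].

*Proof.* Part (i) follows from $(K_--\lambda_j)\psi_j=2B\psi_j$ and $(\lambda_k'-K_+)\psi'_k=2B\psi'_k$.

For (ii) let $I(t)=\int_0^t\mathcal T(e^{-sK_+}e^{-(t-s)K_-})ds$. In the fibres, $\partial_{\bar p}K_+=Z$, $\partial_{\bar p}Z^*=1$ and $Ze^{-sK_+}Z^*=K_-e^{-sK_-}$. Duhamel's formula gives

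$$\partial_{\bar p}\operatorname{Tr}(e^{-tK_+}Z^*)=\operatorname{Tr}e^{-tK_+}-\int_0^t\operatorname{Tr}\bigl(e^{-sK_+}K_-e^{-(t-s)K_-}\bigr)ds.$$

The left side is a derivative of a smooth periodic function of $p$. Averaging over $p$ we get $I'(t)=0$.

Since $K_--K_+$ is bounded, the Dyson series and Hölder's inequality for traces give $I(t)=(1+O(t))\,t\,\mathcal Te^{-tK_+}$. This tends to $1/4\pi$ as $t\to0$, so $I\equiv1/4\pi$. In other words,

$$\iint_0^1e^{-t(s\lambda+(1-s)\lambda')}ds\,d\nu=\frac1{4\pi t}\qquad\text{for all }t>0.$$

Hence the image of $ds\,d\nu$ under $s\lambda+(1-s)\lambda'$ is $(4\pi)^{-1}$ times Lebesgue measure on $[0,\infty)$. Integrating $G'$ against it gives (2.2). ∎

### 2.2 Estimates

Write $B=\varepsilon+2\varepsilon^2b$ and $N=\mu/2\varepsilon$. Let $r(u)=(1+u)^{-1}$ for $u\ge0$ and $r(u)=(1+u)_+$ for $u\le0$. Put $f_\delta=f+\delta r^{3/2}$ and

$$\mathsf S_\delta=\frac\pi\varepsilon\,\mathcal Tf_\delta\Bigl(\frac{\mu-K}{2\varepsilon}\Bigr)-\Sigma_0(N).\tag{2.3}$$

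For constant $b$ and $\delta=0$ this quantity is $\omega(N-\mu b)+o(1)$.

**Proposition 2.2.** *Let $0<\delta\le1\le M$. Let $\varepsilon$ and $\|\partial A\|_\infty$ be small enough, depending on $\delta$ and $M$. Then for every convex $L$ with $M^{-1}z^2-M\le L(z)\le M(1+z^2)$,*

$$\mathsf S_\delta\le\max_z\bigl(\omega(N-z)-L(z)\bigr)+\langle L(\mu b)\rangle+C\delta\langle1+b^2\rangle.\tag{2.4}$$

*The constant $C$ does not depend on $\delta$, $M$ or $\ell$.*

*Proof.* We construct a test function for (2.2). Below, $C'$ denotes constants depending on $\delta$ and $M$.

*Step 1.* Choose $\tilde f\in C^\infty$ with $f_\delta\le\tilde f\le f_\delta+\delta$ and $\tilde f=f_\delta$ for $|u|\ge2$. Define $\tilde\Sigma$ from $\tilde f$ as $\Sigma$ was defined from $f$. Let $\tilde\omega=\omega+\sum_{m\in\mathbb Z}(\tilde f-f)(\cdot-m)$, so that $|\tilde\omega-\omega|\le C\delta$. By (1.9),

$$\tilde\Sigma=\Sigma_0+\tilde\omega+O(u^{-1/2})\qquad(u\ge2),\tag{2.5}$$

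with a smooth remainder whose derivatives obey the same bound. In particular $\tilde\omega$ is smooth, and $\tilde f''$ and $\tilde\Sigma'''$ are bounded. Let

$$\Delta(u,t)=\tfrac12\bigl(\tilde f(u)+\tilde f(u-1-t)\bigr)-\tilde\Sigma[u,u-1-t].$$

Then $\Delta(u,0)=0$ and $|\partial_t^2\Delta|\le C'$. Therefore

$$\Delta(u,t)\le d(u)t+C't^2,\qquad d(u)=-\tfrac12\tilde f'(u-1)+\int_0^1s\,\tilde\Sigma''(u-s)ds.\tag{2.6}$$

The function $d$ is bounded and vanishes for $u\le-2$. By (2.5) and integration by parts, $d(u)=-\tilde\omega'(u)+O(u^{-1/2})$ as $u\to\infty$.

*Step 2.* For $0\le\tau\le2$ consider the Hopf–Lax function

$$S(\tau,\varphi)=\max_z\bigl(\tilde\omega(\varphi-\tau z)-\tau L(z)\bigr).$$

For $\tau>0$ a maximizer satisfies $L(z)-L(0)\le\|\tilde\omega'\|_\infty|z|$, so $|z|\le C'$. Hence $S$ is Lipschitz with constant $C'$. Convexity of $L$ gives

$$S(\tau+s,\varphi+sz)\ge S(\tau,\varphi)-sL(z)\qquad(s\ge0,\ z\in\mathbb R).$$

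Let $S_\eta$ be a mollification of $S$ at a small scale $\eta$. It satisfies the same inequality for $\tau\ge\eta$, and so $-\partial_\tau S_\eta-z\partial_\varphi S_\eta\le L(z)$.

Put $T(\tau,\varphi)=\chi(\tau/\eta)(S_\eta-\tilde\omega)$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Since $|S_\eta-\tilde\omega|\le C'\eta$ for $\eta\le\tau\le2\eta$, we have $|\nabla T|\le C'$ uniformly in $\eta$. Moreover

$$-\partial_\tau T-z(\partial_\varphi T+\tilde\omega')\le L(z)\qquad(2\eta\le\tau\le1,\ z\in\mathbb R).\tag{2.7}$$

Let $R(u)=T(u/N,u)$. For $u,u'\le N$ write $u-u'=1+\xi/N$. Then

$$\bigl|N\,R[u,u']-(\partial_\tau T+\xi\,\partial_\varphi T)(u/N,u)\bigr|\le C_\eta'N^{-1}(1+\xi^2).\tag{2.8}$$

For $|\xi|\le N/2$ this is Taylor's formula, because $R(u')=T(u'/N,u-\xi/N)$ by periodicity. For $|\xi|>N/2$ every term on the left is $O(\xi^2/N)$.

*Step 3.* Let $\Theta=\tilde\Sigma+R$ and

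$$\Lambda(u,u')=N\Bigl(\tfrac12\bigl(\tilde f(u)+\tilde f(u')\bigr)-\Theta[u,u']\Bigr).$$

This vanishes if $u,u'\le-2$. So (2.6) and (2.8) give

$$\Lambda\le l_0(u)+l_1(u)\xi+C'_\eta N^{-1}(1+\xi^2)\bigl(1_{u>-2}+1_{u'>-2}\bigr),\tag{2.9}$$

where $l_0=-\partial_\tau T$ and $l_1=d-\partial_\varphi T$ vanish for $u\le-2$. By (2.7), for all real $z$,

$$l_0(u)+l_1(u)z\le L(z)+C'(1+z^2)\times\begin{cases}(\eta N)^{-1/2},&2\eta N\le u\le N,\\ 1,&-2<u<2\eta N.\end{cases}\tag{2.10}$$

Now substitute $u=(\mu-\lambda)/2\varepsilon$ and $u'=(\mu-\lambda')/2\varepsilon$. Formula (2.2) becomes $\frac{4\pi}\mu N\int\Theta[u,u']d\nu=\Theta(N)$. Hence

$$\mathsf S_\delta\le\Theta(N)-\Sigma_0(N)+\frac{4\pi}\mu\int\Lambda\,d\nu.$$

By (2.5),

$$\Theta(N)-\Sigma_0(N)=S_\eta(1,N)+O(N^{-1/2})\le\max_z\bigl(\omega(N-z)-L(z)\bigr)+C\delta+C'(\eta+N^{-1/2}).$$

We integrate (2.9) by means of (2.1). This replaces $\xi$ by $\mu b(x)$, and $\nu$ by the spectral measure of $K_\pm$ at the point $x$, averaged over $x$. Multiply this spectral measure by $4\pi/\mu$. By Proposition 1.2(ii), it then gives mass $1+o(1)$ to $\{u>-2\}$ and mass $2\eta+o(1)$ to $\{-2<u<2\eta N\}$. Therefore (2.10) yields

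$$\frac{4\pi}\mu\int\Lambda\,d\nu\le\langle L(\mu b)\rangle+\bigl(C'\eta+o(1)\bigr)\langle1+b^2\rangle,$$

where $o(1)\to0$ as $\varepsilon,\|\partial A\|_\infty\to0$ with $\delta,M,\eta$ fixed. It remains to choose $\eta$ with $C'\eta\le\delta$. ∎

Since $\omega''$ is bounded below, we can fix $c\in(0,\frac12]$, independent of $\varepsilon$ and $\mu$, such that $\theta^{-1}y^2-cW_\mu(y)$ is convex.

**Corollary 2.3.** *If $\varepsilon$ and $\|\partial A\|_\infty$ are small enough, depending on $\delta$, then*

$$\mathsf S_\delta\le\bigl\langle\theta^{-1}b^2-cW_\mu(b)\bigr\rangle-(1-c)W_\mu^{**}(\langle b\rangle)+C\delta\langle1+b^2\rangle.\tag{2.11}$$

*Proof.* Suppose first that $|\langle b\rangle|\le\delta^{-1/2}$. Let $q$ be the slope of $W_\mu^{**}$ at $\langle b\rangle$, and take

$$L(\mu y)=\theta^{-1}y^2-cW_\mu(y)-(1-c)qy.$$

This $L$ is admissible with $M=M(\delta)$. The maximum in (2.4) equals $(1-c)\bigl(q\langle b\rangle-W^{**}_\mu(\langle b\rangle)\bigr)$, which gives (2.11).

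Otherwise $1\le\delta\langle b^2\rangle$. Taking $L=\delta z^2$ we get $\mathsf S_\delta\le C\delta\langle1+b^2\rangle$. Both $W_\mu$ and $W_\mu^{**}$ differ from $\theta^{-1}y^2$ by $O(1)$, and $\langle b\rangle^2\le\langle b^2\rangle$. So (2.11) holds again. ∎

## 3. Motion along the field

### 3.1 One-dimensional estimate

As in Laptev and Weidl [LW], we regard the transversal operator as a potential on the line and use the Jost determinant. Their inequality has the classical constant for Riesz means of order at least $3/2$. For order $1$ the best constant is larger by the factor $2/\sqrt3$ [RS]. We need the classical constant, and we pay for it with a gradient term.

Let $\mathsf V(x)$ and $\mathsf U(x)$ be self-adjoint operators in a separable Hilbert space, with $\mathsf V=1$ and $\mathsf U=0$ for $|x|\ge x_0$. Denote the Hilbert–Schmidt norm by $\|\cdot\|_2$. We assume that:

- $\mathsf V-1$ has bounded rank and is Lipschitz in this norm;
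- $\mathsf U$ is measurable and bounded in this norm;
- a fixed self-adjoint involution $J$ commutes with $\mathsf V$ and anticommutes with $\mathsf U$.

Let $\rho:\mathbb R\to[0,\infty)$ be $1$-Lipschitz, positive on $(-\infty,0]$ and zero on $[\frac12,\infty)$. Put

$$w_m(v)^2=(|v|+\rho(v))^{-m/2}\log\bigl(2+v_-/\rho(v)\bigr),$$

where $v_-/\rho=0$ for $v\ge0$.

**Proposition 3.1.** *With an absolute constant $C$,*

$$\mathsf R(D^2+\mathsf V+\mathsf U)\le\int\operatorname{tr}\Bigl(\frac2{3\pi}\mathsf V_-^{3/2}+\rho(\mathsf V)^{3/2}\Bigr)dx+C\int\Bigl(\|\mathsf V'w_3(\mathsf V)\|_2^2+\|\mathsf Uw_1(\mathsf V)\|_2^2\Bigr)dx.\tag{3.1}$$

*Proof.* It suffices to treat $n\times n$ matrices. Indeed, compress to an exhausting sequence of finite-dimensional $J$-invariant subspaces. The left side converges by the variational principle, and the right side by dominated convergence.

*Step 1.* For $\operatorname{Re}z<1$ let $s_0=\sqrt{1-z}$. Let $\Psi$ be the matrix solution of $\Psi''=(\mathsf V+\mathsf U-z)\Psi$ that equals $e^{s_0x}$ for $x\le-x_0$. For $x\ge x_0$ it has the form $\mathsf a(z)e^{s_0x}+\mathsf b(z)e^{-s_0x}$. Put

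$$G(z)=\det\mathsf a(z)\,\exp\Bigl(-\frac1{2s_0}\int\operatorname{tr}(\mathsf V-1)dx\Bigr).$$

This function is holomorphic. It vanishes at each eigenvalue to an order at least equal to the multiplicity.

With $\mathsf W=\mathsf V+\mathsf U-1$, the Volterra series gives, for $\operatorname{Re}z\le0$,

$$\mathsf a=1+\frac1{2s_0}\int\mathsf W+\frac1{4s_0^2}\iint_{x>x'}\mathsf W(x)\mathsf W(x')+O(|z|^{-3/2}).$$

The terms of order $s_0^{-2}$ cancel in $\operatorname{tr}\log\mathsf a$, and $\operatorname{tr}\mathsf U=0$. Hence $G=1+O(|z|^{-3/2})$. Write the Poisson–Jensen formula for the left half-plane at $z=-y$, multiply by $y$ and let $y\to\infty$. We obtain

$$\mathsf R(D^2+\mathsf V+\mathsf U)\le\frac1{2\pi}\int_{-\infty}^\infty\log|G(it)|\,dt.\tag{3.2}$$

We estimate the integrand for $t>0$. The case $t<0$ is the same with $i$ replaced by $-i$.

*Step 2.* Let

$$\tau(v)=\max(t,\rho(v)),\qquad s(v)=\sqrt{v-i\tau(v)},\qquad k(v)=\operatorname{Re}s(v)>0.$$

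Below $s$, $k$ and $Y=\tau-t$ are evaluated at $\mathsf V(x)$. The matrices $\Phi_\pm=s\Psi\pm\Psi'$ satisfy

$$\Phi_\pm'=\pm s\Phi_\pm+\tfrac12(s'\pm\mathsf U\pm iY)s^{-1}(\Phi_++\Phi_-).$$

For the $2n\times n$ matrix $\Phi=(\Phi_+,\Phi_-)^T$ write this as $\Phi'=(\operatorname{diag}(s,-s)+\Gamma+\Gamma_Y)\Phi$, where $\Gamma_Y$ collects the terms containing $Y$. The trace norm of $\Gamma_Y$ is $\operatorname{tr}Y|s|^{-1}$.

Let $\Pi$ be the orthogonal projector onto the range of $\Phi$. Put $\Pi_0=\operatorname{diag}(1,0)$ and $X=\operatorname{diag}(k,-k)$. Then

$$\tfrac12(\log\det\Phi^*\Phi)'=\operatorname{Re}\operatorname{tr}\Pi(X+\Gamma+\Gamma_Y).$$

Since $\Pi$ and $\Pi_0$ are projectors, $\operatorname{tr}(\Pi-\Pi_0)X=-\||X|^{1/2}(\Pi-\Pi_0)\|_2^2$. Applying the Schwarz inequality to $\operatorname{tr}(\Pi-\Pi_0)\Gamma$ we get

$$\tfrac12(\log\det\Phi^*\Phi)'\le\operatorname{tr}k+\operatorname{Re}\operatorname{tr}\Pi_0\Gamma+\tfrac14\|\Gamma|X|^{-1/2}\|_2^2+\operatorname{tr}Y|s|^{-1}.\tag{3.3}$$

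Because of $J$ we have $\operatorname{tr}\mathsf Us^{-1}=0$. So $\operatorname{Re}\operatorname{tr}\Pi_0\Gamma=\frac12(\log|\det s|)'$, and this integrates to zero.

All values of $s$, as well as $\sqrt{v-it}$, lie in one quadrant. Hence

$$k\le\operatorname{Re}\sqrt{v-it}+Y|s|^{-1},\qquad|s(v')-s(v)|\le\sqrt2\,|v'-v|\,|s(v)|^{-1}.$$

Apply the second bound to the matrix elements of $s(\mathsf V(x'))-s(\mathsf V(x))$ between eigenbases of $\mathsf V(x')$ and $\mathsf V(x)$, and let $x'\to x$. This gives

$$\|\Gamma|X|^{-1/2}\|_2^2\le2\bigl\|\mathsf V'|s|^{-2}k^{-1/2}\bigr\|_2^2+\bigl\|\mathsf U|s|^{-1}k^{-1/2}\bigr\|_2^2=:e(x,t).$$

At $x=-x_0$ we have $\Phi_+=2s_0e^{s_0x}$ and $\Phi_-=0$. At $x=x_0$ we have $\Phi_+=2s_0\mathsf ae^{s_0x}$. Integrating (3.3) therefore yields

$$\log|G(it)|\le\int\Bigl\{\operatorname{Re}\operatorname{tr}\Bigl(\sqrt{\mathsf V-it}-\sqrt{1-it}-\frac{\mathsf V-1}{2\sqrt{1-it}}\Bigr)+2\operatorname{tr}Y|s|^{-1}+\tfrac14e(x,t)\Bigr\}dx.$$

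*Step 3.* We integrate over $t>0$. Direct calculation gives

$$\int_0^\infty\operatorname{Re}\Bigl(\sqrt{v-it}-\sqrt{1-it}-\frac{v-1}{2\sqrt{1-it}}\Bigr)dt=\tfrac23v_-^{3/2},\qquad\int_0^\infty Y|s|^{-1}dt\le\tfrac12\rho^{3/2}.$$

Further, $k\ge\tau/(2|s|)$ for $v\le0$, and $k\ge|s|/\sqrt2$ for $v\ge0$. Also $|s|^2\ge\max(|v|,\tau)$. So $\int_0^\infty|s|^{-1-m}k^{-1}dt\le Cw_m(v)^2$ for $m=1,3$. Together with (3.2) this proves (3.1). ∎

### 3.2 Periodic fields

Let $A=\frac\varepsilon2(-x_2,x_1,0)+2\varepsilon^2a$ on $\mathbb R^3$, where $a$ is the sum of an affine function and a Lipschitz $\ell\mathbb Z^3$-periodic one. Assume that the flux $(\varepsilon+2\varepsilon^2\langle b_3\rangle)\ell^2$ belongs to $2\pi\mathbb Z$. Let $H_\ell$ be the Dirichlet realization of $\mathcal D_A^2-\mu$ in $(0,\ell)^3$.

**Proposition 3.2.** *If $\varepsilon$ and $\|\partial A\|_\infty$ are small enough, depending on $\delta$, then*

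$$\frac{2\pi\,\mathsf R(H_\ell)}{(2\varepsilon)^{5/2}\ell^3}-\Sigma_0\Bigl(\frac\mu{2\varepsilon}\Bigr)\le\bigl\langle\theta^{-1}b_3^2-cW_\mu(b_3)\bigr\rangle-(1-c)W_\mu^{**}(\langle b_3\rangle)+C\delta\langle1+|b|^2\rangle+\frac{C_{\varepsilon,\delta}}\ell.\tag{3.4}$$

*Proof.* By mollification we may assume that $a$ is smooth. Let $B=\nabla\times A$ and $B_\perp=(B_1,B_2)$. Remove $A_3$ by a gauge transformation. Then

$$\mathcal D_A^2=D_3^2+K(x_3)+U(x_3),\qquad K=\mathcal D_\perp^2,\qquad U=-\sigma_1B_1-\sigma_2B_2,$$

where $\mathcal D_\perp$ is the two-dimensional Dirac operator.

The derivative $\mathcal D_\perp'$ in $x_3$ is multiplication by a periodic matrix of norm $|B_\perp|$. So all the operators $K(x_3)$ have the same Bloch decomposition. Each is gauge equivalent to the operator with potential $(A_1,A_2)(\cdot,x_3)$, so Proposition 1.2 and Section 2 apply to it.

A function satisfying the Dirichlet condition, multiplied by $e^{-i(p_1x_1+p_2x_2)}$, is an admissible function in the fibre $p$. We may therefore estimate $\mathsf R(H_\ell)$ in any fibre and then average over $p$.

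Choose a smooth non-decreasing $\phi$ with $\phi(v)\le v$, such that $\phi(v)=v$ for $v\le\frac12$ and $\phi(v)=1$ for $v\ge2$. Put

$$\mathsf P=1(K\le\mu+3),\qquad\mathsf V=\phi(K-\mu),\qquad\mathsf U=U-(1-\mathsf P)U(1-\mathsf P).$$

Since $\|U\|\le1$, we have $K-\mu+U\ge\mathsf V+\mathsf U$. Outside $[0,\ell]$ set $\mathsf U=0$, and join $\mathsf V$ linearly to $1$ over two intervals of unit length.

Apply Proposition 3.1 with $J=\sigma_3$ and $\rho(v)=2\varepsilon\delta^{2/3}r(-v/2\varepsilon)$. The average rank of $\mathsf V-1$ is $O(\ell^2)$, so the two added intervals contribute at most $C_{\varepsilon,\delta}\ell^2$. On $[0,\ell]$, the first integrand in (3.1) averages to

$$\ell^2(2\varepsilon)^{3/2}\,\mathcal Tf_\delta\Bigl(\frac{\mu-K}{2\varepsilon}\Bigr).$$

We estimate it by Corollary 2.3, noting that the mean of $b_3$ over every horizontal section is $\langle b_3\rangle$.

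It remains to estimate the gradient terms. Our choice of $\rho$ gives

$$w_3(v)^2\le C_\delta\,\varepsilon^{-3/2}(1+|v|/\varepsilon)^{-1},\qquad w_1(v)^2\le C_\delta\,\varepsilon^{-1/2}.$$

We have $\mathsf V=\psi(\mathcal D_\perp)$ with $\psi(m)=\phi(m^2-\mu)$. In an eigenbasis of $\mathcal D_\perp$, therefore, $\mathsf V'_{jk}=\psi[m_j,m_k](\mathcal D_\perp')_{jk}$. The divided difference is bounded, and it vanishes unless one of the two eigenvectors lies in the range of $\mathsf P$. Hence

$$\|\mathsf V'w_3(\mathsf V)\|_2^2+\|\mathsf Uw_1(\mathsf V)\|_2^2\le C\|\mathcal D_\perp'\mathsf Pw_3(\mathsf V)\|_2^2+C_\delta\,\varepsilon^{-1/2}\bigl\||B_\perp|\mathsf P\bigr\|_2^2.$$

By Proposition 1.2, $\mathsf P(x,x)\le C$ and $1(|K-\mu|\le\varepsilon^{1/2})(x,x)=o(1)$. After averaging over $p$ and integrating over $x_3$, the last expression is thus at most

$$o(1)\,C_\delta\,\varepsilon^{-3/2}\ell^3\langle|B_\perp|^2\rangle\le\delta\,\varepsilon^{5/2}\ell^3\langle|b|^2\rangle,$$

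provided $\varepsilon$ and $\|\partial A\|_\infty$ are small. ∎

## 4. Global theory

### 4.1 Removing large fields

**Proposition 4.1.** *Let $\|\partial\tilde A\|_\infty\le1$, and let $A-\tilde A\in\dot H^1$ vanish outside a set $X$. Let $|F|\le M$. Then*

$$\mathsf R(\mathcal D_A^2-F)\le\mathsf R(\mathcal D_{\tilde A}^2-F)+C(M)\,\mathsf m,\qquad\mathsf m=|X|+\|\partial(A-\tilde A)\|^2.\tag{4.1}$$

*Proof.* Divide $\mathbb R^3$ into unit cubes. Call a cube $Q$ *bad* if $|Q\cap X|>\frac12$ or $\int_Q|\partial(A-\tilde A)|^2>1$. There are at most $2\mathsf m$ bad cubes.

Let $\alpha=|A-\tilde A|$ on the other cubes and $\alpha=0$ on the bad ones. By the Sobolev–Poincaré inequality, $\|\alpha\|_{L^6(Q)}\le C$ for every $Q$, and $\int\alpha^2\le C\mathsf m$. Since $\alpha\le\alpha^2+1_X$, also $\int\alpha\le C\mathsf m$.

Take a partition $\chi_0^2+\sum_{j\ge1}\chi_j^2=1$ with the following properties. The function $\chi_0$ vanishes on the bad cubes. The other functions, at most $C\mathsf m$ in number, are supported in cubes of side $3$ with bounded overlap. The function $I=\sum_{j\ge0}|\nabla\chi_j|^2$ is bounded and satisfies $\int I\le C\mathsf m$. By the IMS formula,

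$$\mathcal D_A^2-F=\sum_{j\ge0}\chi_j(\mathcal D_A^2-F-I)\chi_j.$$

For $j\ge1$, subtract from $A$ its mean over the doubled cube and cut it off there. By the Poincaré inequality and (1.7), the $j$-th term contributes at most $C(1+\int|\partial A|^2)$, the integral being over the doubled cube. These contributions sum to $O(\mathsf m)$.

For $j=0$ put $\tilde H=\mathcal D_{\tilde A}^2-F$ and $\eta=\min(\alpha,\frac18)$. The Schwarz inequality bounds this term from below by $\chi_0(\tilde H-\mathsf Z)\chi_0$, where

$$\mathsf Z=\mathcal D_{\tilde A}\,\eta\,\mathcal D_{\tilde A}+\alpha+8\alpha^2+I\ge0.$$

The function $\alpha^2$ is uniformly locally in $L^3$. So the diamagnetic and Sobolev inequalities give $2\mathsf Z\le\frac12\tilde H+C_0$. Let $\mathsf P=1(\tilde H\le2C_0)$. From $\mathsf Z\le2\mathsf{PZP}+2(1-\mathsf P)\mathsf Z(1-\mathsf P)$ we obtain

$$\tilde H-\mathsf Z\ge\tilde H\mathsf P-2\mathsf{PZP}.$$

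Finally $\mathsf R(\tilde H\mathsf P)=\mathsf R(\tilde H)$, and $\operatorname{Tr}\mathsf{PZP}\le C\int(\alpha+\alpha^2+I)\le C\mathsf m$ by Proposition 1.2(i). ∎

### 4.2 Estimate from below

We return to (1.1)–(1.5). Write

$$\mathsf e(a)=\Upsilon^{-1}\bigl(\mathsf E(A')-\mathsf E_0\bigr)=\theta^{-1}\|\partial a\|^2-\mathsf s(a),\qquad\mathsf s(a)=\Upsilon^{-1}\bigl(\mathsf R(H)+\mathsf E_0\bigr).$$

The rescaling $x\mapsto x/h$ brings us to $h=1$. It turns the vector potential into $\frac\varepsilon2(-x_2,x_1,0)+2\varepsilon^2h^{-1}a(hx)$.

**Proposition 4.2.** *For $0<\delta\le1$, $\varepsilon\le\varepsilon_0(\delta)$, $h\le h_0(\varepsilon,\delta)$ and all $a\in\dot H^1$,*

$$\mathsf e(a)\ge c\,\mathcal G(a)+(1-c)\mathcal G^*-C\delta\bigl(1+\|\partial a\|^2\bigr).\tag{4.2}$$

*Proof.* We use Lipschitz truncation [AF] and the blow-up method [FM].

*Step 1.* Let $X_\Lambda$ be the set where the maximal function of $|\partial a|$ exceeds $\Lambda$. There is $\tilde a\in\dot H^1$ with $|\partial\tilde a|\le C\Lambda$ that coincides with $a$ a.e. outside $X_\Lambda$.

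By the maximal inequality, $\sum\Lambda^2|X_\Lambda|\le C\|\partial a\|^2$, the sum being over dyadic $\Lambda$. So we can choose $\Lambda\in[\varepsilon^{-3/2},\varepsilon^{-7/4}]$ with

$$\Lambda^2|X_\Lambda|\le C|\log\varepsilon|^{-1}\|\partial a\|^2.$$

Then $|X_\Lambda|\le C\varepsilon^3\|\partial a\|^2$ and $\|\partial\tilde a\|^2\le(1+C|\log\varepsilon|^{-1})\|\partial a\|^2$. After rescaling, Proposition 4.1 gives $\mathsf s(a)\le\mathsf s(\tilde a)+C\varepsilon^{1/2}\|\partial a\|^2$. Altogether,

$$\mathsf e(a)-c\,\mathcal G(a)\ge\mathsf e(\tilde a)-c\,\mathcal G(\tilde a)-C|\log\varepsilon|^{-1}\|\partial a\|^2.$$

It is therefore enough to prove (4.2) for fields with $|\partial a|\le C\varepsilon^{-7/4}$. For these, the rescaled potential satisfies $\|\partial A\|_\infty\le C\varepsilon^{1/4}$.

*Step 2.* Fix a small $\varepsilon$. Suppose that (4.2) fails for a sequence of such fields $a_h$, with $h\to0$.

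For these fields $h|\nabla\times A|\le1$, so the first inequality in (1.7) gives $\mathsf R(H)\le Ch^{-3}$. Thus $\mathsf s(a_h)$ is bounded, and the failure of (4.2) implies that $\|\partial a_h\|$ is bounded. Passing to a subsequence, $a_h\to\bar a$ weakly in $\dot H^1$ and locally uniformly. The limit $\bar a$ is Lipschitz.

Let $\varsigma>0$ be small. By the theorems of Rademacher, Lebesgue and Vitali, there are finitely many disjoint cubes $Q_j\subset\Omega$ with sides $\ell_j$, and affine functions $a^j$, such that $|\Omega\setminus\bigcup Q_j|\le\varsigma$ and

$$\sup_{Q_j}|\bar a-a^j|\le\varsigma\ell_j,\qquad\int_{Q_j}|\partial\bar a-\partial a^j|\le\varsigma|Q_j|,\qquad\operatorname{osc}_{Q_j}V\le\varsigma.$$

Let $\psi_j$ be a standard cutoff, equal to $1$ on the concentric cube $(1-2\varsigma)Q_j$ and to $0$ outside $(1-\varsigma)Q_j$. Put $a_h^j=a^j+\psi_j(a_h-a^j)$. For small $h$ we still have $|\partial a_h^j|\le C\varepsilon^{-7/4}$, with $C$ independent of $\varsigma$.

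For small $h$ there is also a cube $Q_j'$ between $(1-\varsigma)Q_j$ and $Q_j$ for which the flux condition of Section 3.2 holds after rescaling. We extend $a_h^j-a^j$ periodically from $Q_j'$.

*Step 3.* Take a partition $\chi_0^2+\sum\chi_j^2=1$, where $\chi_j$ is supported in $(1-2\varsigma)Q_j$ and equals $1$ on $(1-3\varsigma)Q_j$. The IMS error is supported in $\Omega$ and is at most $\varsigma$ for small $h$. By (1.7), the term with $\chi_0$ contributes $O(\varsigma h^{-3})$ to $\mathsf R(H)$.

To each of the other terms we apply Proposition 3.2 in $Q_j'$, with the field $a_h^j$ and $\mu_j=\max_{Q_j}V+\varsigma$. The last term of (3.4) tends to zero as $h\to0$.

Now replace $\mu_j$ by $V(x)$, $\partial a_h^j$ by $\partial a_h$, $\partial a^j$ by $\partial\bar a$, and $\bigcup Q'_j$ by $\Omega$. All gradients are bounded and $\varepsilon$ is fixed, so the resulting error tends to zero with $\varsigma$, uniformly in $h$. Since $\varsigma$ is arbitrary, we get, as $h\to0$,

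$$\mathsf s(a_h)\le\int_\Omega\Bigl(\theta^{-1}b_{h,3}^2-cW_V(b_{h,3})-(1-c)W_V^{**}(\bar b_3)\Bigr)dx+C_1\delta\bigl(1+\|\partial a_h\|^2\bigr)+o(1).$$

Equivalently,

$$\mathsf e(a_h)\ge c\,\mathcal G(a_h)+(1-c)\Bigl(\theta^{-1}\mathcal Q(a_h)+\int_\Omega W_V^{**}(\bar b_3)\Bigr)-C_1\delta\bigl(1+\|\partial a_h\|^2\bigr)-o(1).$$

The form $\mathcal Q$ is weakly lower semicontinuous. So the lower limit of the large bracket is at least $\mathcal G_{\rm rel}(\bar a)$, which is at least $\mathcal G^*$ by Proposition 1.4. This is a contradiction if $C>C_1$. ∎

### 4.3 Main theorem

**Theorem 4.3.** *Let $\Omega$ and $V$ be as in Section 1.1, and let $\theta>0$. There are $c_0>0$ and a positive function $h_0(\varepsilon)$ such that, in the regime (1.5) with $h\le h_0(\varepsilon)$:*

*(i) The minimal energy satisfies*

$$\mathsf E^*=\mathcal E^*+o(\Upsilon)=\mathsf E_0+\Upsilon\bigl(\mathcal G^*+o(1)\bigr).\tag{4.3}$$

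*(ii) Uniformly in $A'\in\dot H^1$,*

$$\mathsf E(A')-\mathsf E^*\ge\Upsilon\Bigl(c_0\bigl(\mathcal G(a)-\mathcal G^*\bigr)-o(1)\Bigr).\tag{4.4}$$

*In particular, let $A'$ be an almost minimizer, that is, $\mathsf E(A')=\mathsf E^*+o(\Upsilon)$. Then $\mathcal G(a)=\mathcal G^*+o(1)$ and $\mathcal E(A')=\mathcal E^*+o(\Upsilon)$.*

*Proof.* Proposition 1.1 and (1.11) give the second equality in (4.3). Next, let $\delta=\delta(\varepsilon)\to0$ slowly enough in Proposition 4.2. By (1.11),

$$\mathsf e(a)-\mathcal G^*\ge\tfrac c2\bigl(\mathcal G(a)-\mathcal G^*\bigr)-o(1).\tag{4.5}$$

For the upper bound fix $\varepsilon$. As a functional of $a$, $h^3\mathcal E$ is continuous on $\dot H^1$ and independent of $h$. So it is almost minimized by a compactly supported, piecewise affine $a$.

Fill most of $\Omega$ with small disjoint cubes on which this $a$ is affine. On each cube take the density matrix $\chi\mathsf P\chi$. Here $\chi$ is a cutoff, and $\mathsf P$ is the spectral projector of the constant field Pauli operator up to the minimum $\mu$ of $V$ on the cube. Its energy is at most $-h^{-3}P(h|\nabla\times A|,\mu)\int\chi^2+O(h^{-1})$.

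Hence $\limsup_{h\to0}h^3\mathsf E^*\le h^3\mathcal E^*$. Decreasing $h_0(\varepsilon)$, we get $\mathsf E^*\le\mathcal E^*+\varepsilon\Upsilon$. Together with (4.5) this proves (i) and (ii). ∎

**Remark 4.4.** The trial states are supported in $\Omega$, and a Dirichlet condition can only raise the energy. So the theorem and its consequences below also hold for the Dirichlet realization in $\Omega$.

## 5. Minimizers

### 5.1 Case $V=\mathrm{const}$

Let $\Omega$ be an ellipsoid with a principal axis along $e_3$, and let $V=1$ on $\Omega$. Let $b^\Omega$ be the orthogonal projection of $1_\Omega e_3$ onto the divergence-free fields in $L^2(\mathbb R^3)$. It is classical that $b^\Omega=(1-\mathfrak n)e_3$ in $\Omega$. The number $\mathfrak n\in(0,1)$ is the demagnetizing factor, equal to $1/3$ for a ball.

Let $\varphi_\pm$ and $N_*$ be given by Proposition 1.3 with $\vartheta=\theta$.

**Theorem 5.1.** *Let $0<s<1$ and put*

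$$N_0=N_*+\mathfrak n\bigl(s\varphi_++(1-s)\varphi_--N_*\bigr),\qquad y_\pm=N_0-\varphi_\pm.\tag{5.1}$$

*In the setting of Theorem 4.3, let $\varepsilon\to0$ with $1/(2\varepsilon)\in N_0+\mathbb Z$. Then for any almost minimizers there are partitions $\Omega=\Omega_+\cup\Omega_-$ such that*

$$\sum_\pm\bigl\|h\nabla\times A-(\varepsilon+2\varepsilon^2y_\pm)e_3\bigr\|_{L^2(\Omega_\pm)}=o(\varepsilon^2),\tag{5.2}$$

*and $|\Omega_+\cap E|\to s|E|$ for every measurable $E\subset\Omega$.*

Thus domains form for every $\theta>0$. They do so on a fraction at least $\mathfrak n(\varphi_+-\varphi_-)$ of each period of the oscillations.

*Proof.* Along our sequence $W=W_1$ and $\mathcal G$ do not depend on $\varepsilon$. Let $\Delta=N_0-N_*$. By Proposition 1.3,

$$W(y)=W^0(y)+2\theta^{-1}\Delta y+\mathrm{const},$$

where $W^0\ge0$ is continuous, grows quadratically and vanishes only at $y_\pm$.

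Let $\bar y$ be the mean of $b_3$ over $\Omega$, and write $b=\bar y(1-\mathfrak n)^{-1}b^\Omega+b'$. Then $(b',b^\Omega)=\int_\Omega b_3'=0$ and $\|b^\Omega\|^2=(1-\mathfrak n)|\Omega|$. Consequently

$$\mathcal Q(a)=\frac{\mathfrak n}{1-\mathfrak n}|\Omega|\bar y^2+\mathcal Q',\qquad\mathcal Q'=\|\operatorname{div}a\|^2+\|b'\|^2-\int_\Omega b_3'^2\ge0.$$

By (5.1), $y_*:=sy_++(1-s)y_-=-\Delta(1-\mathfrak n)/\mathfrak n$. Completing the square, we find

$$\mathcal G(a)=\mathrm{const}+\theta^{-1}\mathcal Q'+\frac{\mathfrak n|\Omega|}{\theta(1-\mathfrak n)}(\bar y-y_*)^2+\int_\Omega W^0(b_3)dx.\tag{5.3}$$

The same formula holds for $\mathcal G_{\rm rel}$ with $(W^0)^{**}$ in place of $W^0$, and $(W^0)^{**}(y_*)=0$. So the constant is $\min\mathcal G_{\rm rel}=\mathcal G^*$. By Theorem 4.3(ii), each of the other three terms in (5.3) tends to zero.

It follows that $b_1$, $b_2$ and $\operatorname{dist}(b_3,\{y_+,y_-\})$ tend to zero in $L^2(\Omega)$. Let $\Omega_+$ be the set where $b_3$ is closer to $y_+$. This gives (5.2).

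The fields $b'$ are bounded in $L^2$ by (1.11). Since $\mathcal Q'\to0$, any weak limit of $b'$ is parallel to $e_3$ and supported in $\bar\Omega$. Being divergence-free, it vanishes. So $b_3\to y_*$ weakly in $L^2(\Omega)$. By (5.2), this means that $1_{\Omega_+}\to s$ weakly. ∎

### 5.2 Case $\nabla V\ne0$

For $\vartheta>0$ and $0\le\mathfrak n\le1$ define

$$m(N)=\max_z\Bigl(\omega_\vartheta\bigl(N-(1-\mathfrak n)z\bigr)-\frac{1-\mathfrak n}\vartheta z^2\Bigr),\qquad g(\vartheta,\mathfrak n)=\int_0^1m(N)dN.\tag{5.4}$$

By Proposition 1.3, $g\ge\int_0^1\omega_\vartheta>\int_0^1\omega=0$.

**Theorem 5.2.** *In the setting of Theorem 4.3, let $V\in C^2(\bar\Omega)$ and $\nabla V\ne0$ a.e. in $\Omega$. Then the asymptotics (1.6) holds.*

*Proof.* By (4.3) we must find the limit of $\mathcal G^*=\inf\mathcal G_{\rm rel}$. Let $n=\nabla V/|\nabla V|$, $\mathfrak n=n_3^2$ and $\vartheta=\theta V^2$, so that $m=m(x,N)$. The function

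$$\mathcal W(x,N,b)=\theta^{-1}|b|^2-\omega_\vartheta(N-Vb_3)$$

is convex in $b$. Let $\mathcal W^*$ be its Legendre transform in $b$.

The function $m$ is Lipschitz and periodic in $N$. Where $\partial_Nm$ exists, $z=-\frac\vartheta2\partial_Nm$ is a maximizer in (5.4) and $\partial_Nm=\omega_\vartheta'(N-(1-\mathfrak n)z)$. Put

$$b^\circ=\frac zV(e_3-n_3n),\qquad q^\circ=-\frac{2z}{\theta V}n_3n.$$

Then $\nabla_b\mathcal W(b^\circ)=q^\circ$ and $b^\circ\cdot q^\circ=0$. Hence

$$\mathcal W(x,N,b^\circ)=-m=-\mathcal W^*(x,N,q^\circ).\tag{5.5}$$

The function $z$ is bounded and has mean zero in $N$. So it can be approximated in $L^2(\Omega\times(0,1))$ by $\partial_N\mathcal Z$, where $\mathcal Z(x,N)$ is smooth, periodic in $N$, and compactly supported in $x\in\Omega\cap\{\nabla V\ne0\}$. Define

$$a=\frac{2\varepsilon\,\mathcal Z(x,V/2\varepsilon)}{V|\nabla V|}\,e_3\times n,\qquad\phi=-\frac{4\varepsilon\,n_3\,\mathcal Z(x,V/2\varepsilon)}{\theta V|\nabla V|}.$$

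Then $\operatorname{div}a=O(\varepsilon)$. Up to $O(\varepsilon)$, the fields $\nabla\times a$ and $\nabla\phi$ are $b^\circ$ and $q^\circ$ with $z$ replaced by $\partial_N\mathcal Z(x,V/2\varepsilon)$. Every curl is orthogonal to $\nabla\phi$, so

$$-\int_\Omega\mathcal W^*\Bigl(x,\frac V{2\varepsilon},\nabla\phi\Bigr)dx\le\inf\mathcal G_{\rm rel}\le\int_\Omega\mathcal W\Bigl(x,\frac V{2\varepsilon},\nabla\times a\Bigr)dx+O(\varepsilon^2).$$

The image of Lebesgue measure on $\Omega$ under $V$ is absolutely continuous. By the Riemann–Lebesgue lemma, $\int_\Omega F(x,V/2\varepsilon)dx\to\int_\Omega\int_0^1F\,dN\,dx$ for continuous $F$ periodic in $N$.

We let $\varepsilon\to0$, and then $\partial_N\mathcal Z\to z$ in $L^2$. The last step is allowed because $\mathcal W$ and $\mathcal W^*$ are convex with quadratic growth. By (5.5), both bounds converge to $-\int_\Omega g(\theta V^2,n_3^2)dx$. ∎

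**Remark 5.3.** (i) Under the assumptions of Theorem 5.2, the same lemma gives $\mathcal G(0)\to0$. Without the self-generated field the oscillations average out. With it, they leave a negative term of the full size $\Upsilon$.

(ii) Our results are asymptotic and concern zero temperature. The function $h_0(\varepsilon)$ comes from compactness and is not explicit. We do not determine the width or arrangement of the domains, which should depend on a wall energy lying below our remainder.
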